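# Geometric lifts of $p$-adic étale sheaves and an analogue of Serre's conjecture

Claude

*Autonomous unpublished manuscript*

Fix a prime number $p$ and a connected affine scheme $X$ of characteristic $p$. If $f:Y\to X$ is smooth and projective, and $R^if_*\mathbb Z_p$ is lisse and torsion free, then this sheaf gives a representation of $\pi_1(X)$ in some $\mathrm{GL}_d(\mathbb Z_p)$. Call the representations obtained in this way *geometric*; no subquotients or twists are allowed. They are scarce. An affine curve over a finite field has uncountably many $p$-adic characters, but only countably many isomorphism classes of geometric representations. We prove that the distinction disappears modulo every power of $p$.

**Theorem.** *Every continuous representation $\rho:\pi_1(X)\to\mathrm{GL}_d(\mathbb Z/p^n)$ lifts to a geometric representation $\tilde\rho:\pi_1(X)\to\mathrm{GL}_d(\mathbb Z_p)$. In particular, every continuous representation of $\pi_1(X)$ in $\mathrm{GL}_d(\mathbb Z_p)$ is a uniform limit of geometric ones.*

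In their paper on Katz's conjecture, Emerton and Kisin showed that $\rho$ has a continuous lift when $X$ is smooth over $\mathbb F_p$, and a lift with rational $L$-function when $X$ is open in the line ([12, 6.2, 6.3]). They obtain these by lifting a Frobenius matrix, and there is no reason for the result to be geometric.

Geometric representations are known to be special. Their $L$-functions are meromorphic, by Wan's proof [23] of Dwork's conjecture, whereas those of general representations are not [22]. Their ramification grows in a controlled way [17], and their monodromy groups are constrained by the parabolicity theorem [7]. Kramer-Miller asks which properties they share and how to recognize them ([17, §1.1]). Liu and Wan describe their classification as the $p$-adic Langlands program for function fields, and note that it is open even in rank one ([19, §3]). The theorem determines the closure of the set of geometric representations: no property visible modulo $p^n$ distinguishes them. For a variety over a finite field our lifts have meromorphic $L$-functions, by [23]. We do not assert that these are rational.

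The point of the theorem is that $\tilde\rho$ has the same rank as $\rho$. One can always embed $\rho$ in a permutation representation, but this increases the rank. Over a field one can realize $\rho$ in $H^1(Y,\mathbb Z/p^n)$ by Serre's construction [21], but it then comes from torsion in the integral cohomology.

If the field of constants is large enough and one allows coefficients, families of curves suffice. Over a field the statement is as follows.

**Theorem.** *Let $K$ be a field containing $\mathbb F_q$, where $q>6p^2d^2$. Let $\mathfrak p$ be a prime of $\mathbb Z[\zeta_{p(q-1)}]$ above $p$. Every continuous representation*
$$\mathrm{Gal}(K^{\rm sep}/K)\to \mathrm{GL}_d(\mathbb Z[\zeta_{p(q-1)}]/\mathfrak p^n)$$
*is isomorphic to $A[\mathfrak p^n](\overline K)$ for some abelian variety $A/K$ with an action of $\mathbb Z[\zeta_{p(q-1)}]$.*

The closest earlier result that we know is the theorem of Pries and Ulmer [20] that every $BT_1$ group scheme over $\overline{\mathbb F}_p$ is a direct factor of the $p$-torsion of a Jacobian. There is no Galois action in that setting. Over $\mathbb Q$, there are symplectic mod $p$ representations with cyclotomic multiplier which are not the $p$-torsion of an abelian variety [6].

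We also show that every $p$-adic representation of $\pi_1(X)$ lies in a family over an Iwasawa algebra whose classical points come from algebraic geometry (Theorem 1.7). Combining our constructions with the Langlands correspondence gives the following result.

**Theorem.** *Let $K$ be a global field of characteristic $p$, and let $\bar\rho:\mathrm{Gal}(K^{\rm sep}/K)\to \mathrm{GL}_d(\overline{\mathbb F}_p)$ be continuous and irreducible. There is a cuspidal automorphic representation of some $\mathrm{GL}_N(\mathbb A_K)$ whose Hecke polynomials reduce modulo $p$ to the Frobenius polynomials of $\bar\rho$ at almost all places.*

Böckle and Khare [4] formulated an analogue of Serre's conjecture for mod $\ell$ representations of $K$ with $\ell\ne p$. Esnault and Kerz [13] study a related density problem, also for $\ell\neq p$. The theorem above is a counterpart for $\ell=p$. Here $N$ may exceed $d$, since only the unit roots survive reduction modulo $p$.

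The paper is organized as follows.

Section 1 contains the precise statements.

Section 2 computes the cohomology of a rank one sheaf in terms of a Cartier operator. This is a relative form of the calculation in [12, §§4–5], which rests on a construction of Deligne [8].

In Section 3 we show that every local system is the cohomology of a *rank one* sheaf on the complement of a hypersurface.

In Section 4 we use Dwork's pencils to replace this rank one sheaf, modulo $p^n$, by a constant sheaf on another hypersurface complement.

In Section 5 we replace an arbitrary hypersurface complement, however singular its boundary, by a smooth projective family with the same cohomology modulo $p^n$, up to a shift. The family is a wildly ramified cover of projective space, and no resolution of singularities is needed.

Section 6 treats curves. There is no room for extra variables here. Their role is played by Artin–Schreier twists whose exponents have random digits.

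Section 7 deduces automorphy.

## 1. Notation and main results

(1.1) For a finite local ring $\Lambda$, a *$\Lambda$-local system* is a locally constant étale sheaf of free $\Lambda$-modules of constant finite rank. We write $D(h)$ for the locus where a function $h$ is invertible, and $\phi_v$ for geometric Frobenius at a place $v$.

We use freely that $Rf_!$ commutes with base change and with change of coefficients, and satisfies the Künneth formula. In particular, let $\mathcal F$ be a $\Lambda$-local system, and suppose that modulo the maximal ideal $Rf_!\mathcal F$ is a local system placed in one degree. Then $Rf_!\mathcal F$ is a $\Lambda$-local system of the same rank, placed in that degree.

**Theorem 1.2.** *Let $X$ be an affine $\mathbb F_p$-scheme and $\mathcal L$ a $\mathbb Z/p^n$-local system of rank $d$ on $X$. There are an integer $N\geq 2$ and a smooth projective morphism $f:Y\to X$, with $Y$ a finite flat cover of degree $p$ of $\mathbb P^N_X$, such that*
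$$f_*\mathbb Z/p^n=\mathbb Z/p^n,\qquad R^Nf_*\mathbb Z/p^n\cong\mathcal L,\qquad R^if_*\mathbb Z/p^n=0\quad(i\neq 0,N).$$
*Consequently $R^Nf_*\mathbb Z_p$ is lisse and free of rank $d$, and its reduction modulo $p^n$ is $\mathcal L$.*

(1.3) Let $k$ be a field with $q=p^b$ elements, and put $\mathfrak o=W(k)[\zeta_p]$. Let $\pi$ be a uniformizer of $\mathbb Z_p[\zeta_p]$ satisfying $\sum_{i\ge0}\pi^{p^i}/p^i=0$. Let $G=k^\times\times\mathbb F_p$, a cyclic group of order $p(q-1)$.

**Theorem 1.4.** *Let $X$ be a noetherian affine $k$-scheme of finite dimension, and $\mathcal L$ an $\mathfrak o/\pi^n$-local system of rank $d\geq1$ on $X$. Assume that $q>6p^2(d+\dim X)^2$. There are a smooth projective curve $f:C\to X$, which is a $G$-cover of $\mathbb P^1_X$ with geometrically connected fibres, and a faithful character $\chi:G\to\mathfrak o^\times$, such that*
$$R^1f_*\mathbb Z_p\otimes_{\mathbb Z_p[G],\chi}\mathfrak o$$
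*is lisse and free of rank $d$ over $\mathfrak o$, and reduces to $\mathcal L$ modulo $\pi^n$.*

**Corollary 1.5.** *Suppose in addition that $X=\operatorname{Spec}K$ for a field $K$, and identify $\mathfrak o$ with the completion of $\mathbb Z[\zeta_{p(q-1)}]$ at a prime $\mathfrak p$. Then $\mathcal L$ corresponds to the Galois module $A[\mathfrak p^n](\overline K)$ for an abelian variety $A/K$ with an action of $\mathbb Z[\zeta_{p(q-1)}]$.*

(1.6) Let $\Lambda$ be a complete noetherian local $\mathbb Z_p$-algebra with maximal ideal $\mathfrak m$ and finite residue field $\mathbb F$. Put $\tilde\Lambda=W(\mathbb F)[[1+\mathfrak m]]$. There is a tautological surjection $\tilde\Lambda\to\Lambda$. A *classical point* of $\tilde\Lambda$ is a homomorphism $\tilde\Lambda\to\overline{\mathbb Q}_p$ given by a continuous character of finite order of $1+\mathfrak m$. For $\Lambda=\mathbb Z_p$ this is the usual weight space.

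**Theorem 1.7.** *Let $X$ be a connected affine $\mathbb F_p$-scheme and $\rho:\pi_1(X)\to\mathrm{GL}_d(\Lambda)$ a continuous representation. Then $\rho$ lifts to a continuous representation in $\mathrm{GL}_d(\tilde\Lambda)$ whose specialization at each classical point is a direct summand of $R^mg_!\overline{\mathbb Q}_p$, for some smooth affine morphism $g$ to $X$ of relative dimension $m$.*

(1.8) Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in $\overline{\mathbb Q}_p$. If $P(t)=\prod(1-\alpha_it)$, where the $\alpha_i$ are algebraic integers, the *unit factor* of $P$ is the product over those $\alpha_i$ which are $p$-adic units. The *Hecke polynomial* of an automorphic representation at an unramified place is the inverse of its local $L$-factor. Cuspidal representations are not required to be unitary.

**Theorem 1.9.** *Let $K$ be a global field of characteristic $p$. Let $\Lambda$ be $\mathbb Z/p^n$ or a finite field of characteristic $p$. Let $\rho:\mathrm{Gal}(K^{\rm sep}/K)\to\mathrm{GL}_d(\Lambda)$ be continuous and absolutely irreducible modulo $p$. There is a cuspidal automorphic representation $\Pi$ of some $\mathrm{GL}_N(\mathbb A_K)$ with the following property. For almost all $v$, the Hecke polynomial of $\Pi$ at $v$ has algebraic integer coefficients, and its unit factor lies in $\mathbb Z_p[t]$ (respectively $W(\Lambda)[t]$) and reduces to $\det(1-t\rho(\phi_v))$.*

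(1.10) We do not know whether $Y$ in Theorem 1.2 can be replaced by a curve, or whether the condition on $q$ in Theorem 1.4 can be removed.

## 2. Preliminaries on Cartier operators

(2.1) Let $X=\operatorname{Spec}R$, with $R$ a $k$-algebra. The perfection of $R$ is the direct limit of copies of $R$ under the $q$th power map, so a finitely presented scheme over the perfection comes from one of these copies. Perfection does not change the étale site, and pull-back by Frobenius preserves the isomorphism class of an étale sheaf. It therefore suffices to make our constructions over the perfection. *From now until the end of Section 6, $R$ is perfect.*

(2.2) Let $\Lambda$ be a local $W(k)$-algebra of finite cardinality, with maximal ideal $\mathfrak m$ and residue field $\mathbb F$. Put $\tilde R=\Lambda\otimes_{W(k)}W(R)$. This ring is flat over $\Lambda$, and the $q$th power map of $R$ induces a $\Lambda$-linear automorphism $\sigma$ of it. We write $[c]$ for the Teichmüller lift of $c\in R$, and use a bar for reduction modulo $\mathfrak m$.

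Extend $\sigma$ to $\tilde R[x]=\tilde R[x_1,\dots,x_N]$ by $\sigma(x_i)=x_i^q$. Étale morphisms lift uniquely through nilpotent thickenings. We therefore obtain a $\Lambda$-flat sheaf of rings $\tilde{\mathcal O}$ on the étale site of $\mathbb P^N_X$, with an endomorphism $\sigma$. The case $N=0$ is allowed.

For an $m\times m$ matrix $B$ of sections of $\tilde{\mathcal O}$ over an open set, put
$$\mathcal L_B=\ker\bigl(1-B\sigma:\tilde{\mathcal O}^m\to\tilde{\mathcal O}^m\bigr).$$
If $m=1$ and $B=r$ is a unit, we write $\mathcal F_r$ for this sheaf. The next lemma is Katz's correspondence ([15, 4.1], [12, 3.2]) in the form we need.

**Lemma 2.3.** (i) *The map $1-B\sigma$ is surjective. The sheaf $\mathcal L_B$ is constructible and $\Lambda$-flat, and its formation commutes with change of $\Lambda$ and with pull-backs compatible with $\sigma$. If $B$ is invertible, $\mathcal L_B$ is a local system of rank $m$. Moreover $\mathcal F_r\otimes\mathcal F_{r'}\cong\mathcal F_{rr'}$.*

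(ii) *Every $\Lambda$-local system on $X$ is isomorphic to $\mathcal L_B$ for some $B\in M_m(\tilde R)$ such that $B\sigma$ is the direct sum of a bijective operator and zero.*

*Proof.* (i) Modulo $\mathfrak m$, the map $1-B\sigma$ is an endomorphism of the vector group $(\mathbb F\otimes_k\mathbb G_a)^m$ whose differential is the identity. It is therefore étale and surjective. Its kernel is an étale group scheme, which is finite of order $(\#\mathbb F)^m$ if $B$ is invertible. The assertions follow on filtering by powers of $\mathfrak m$, because $\tilde{\mathcal O}$ is $\Lambda$-flat. The last isomorphism is multiplication.

(ii) Given $\mathcal L$, the sheaf $\mathcal L\otimes_\Lambda\tilde{\mathcal O}$ descends to a finite projective $\tilde R$-module $\mathcal E$. The operator $1\otimes\sigma$ is bijective on $\mathcal E$, and its fixed sheaf is $\mathcal L$. Write $\mathcal E$ as a direct summand of $\tilde R^m$, and extend the operator by zero on a complement. $\square$

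(2.4) Suppose that $N\ge1$. Let $\psi$ be the $\sigma^{-1}$-linear operator on $\tilde R[x]$ which sends $x^\beta$ to $x^{\beta/q}$ if $q$ divides every $\beta_i$, and to $0$ otherwise. It satisfies $\psi(\sigma(a)y)=a\psi(y)$. We consider two situations.

(a) We are given $r\in\tilde R[x]$. Let $U\subset\mathbb A^N_X$ be the locus where $r$ is a unit, and put $M=x_1\cdots x_N\tilde R[x]$. The open set $U$ is principal, defined by the norm of $\bar r$ from $\mathbb F\otimes_kR[x]$ to $R[x]$.

(b) We have $\mathbb F=k$, and are given $h\in\tilde R[x]$ and $r\in\tilde R[x,1/h]^\times$. Put $U=D(\bar h)$ and $M=x_1\cdots x_N\tilde R[x,1/h]$. Here $\sigma(h)^a=h^{qa}$ whenever $a$ is a large power of $p$, so $\psi$ extends to $M$.

In both cases let $f:U\to X$ be the projection, and define $\Psi:M\to M$ by $\Psi(y)=\psi(ry)$. Let $\mathrm{Sol}(M)$ be the étale sheaf on $X$ of $\tilde R$-linear maps $\lambda:M\to\tilde{\mathcal O}$ such that $\lambda=\sigma\circ\lambda\circ\Psi$.

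**Proposition 2.5.** *In both situations, $Rf_!\mathcal F_r\cong\mathrm{Sol}(M)[-N]$. The sheaf $\mathrm{Sol}(M)$ is $\Lambda$-flat, and its reduction modulo $\mathfrak m$ is $\mathrm{Sol}(M/\mathfrak mM)$.*

*Proof.* Consider (a). Choose $D>0$ with $(q-1)D>\deg r$, and regard $\tilde{\mathcal O}(-D)$ as the $D$th power of the ideal of the hyperplane at infinity. Let $j:U\to\mathbb P^N_X$ be the inclusion. We claim that
$$0\to j_!\mathcal F_r\to\tilde{\mathcal O}(-D)\xrightarrow{\,1-r\sigma\,}\tilde{\mathcal O}(-D)\to0$$
is exact. By Lemma 2.3 it is enough to check, modulo $\mathfrak m$, that the kernel has zero stalk outside $U$. At such a point, in a local basis, $r\sigma$ is $\sigma$ times a non-unit. The stalk of $\tilde{\mathcal O}/\mathfrak m$ is a product of copies of the strict henselization, permuted cyclically by $\sigma$. On each factor $(r\sigma)^{[\mathbb F:k]}$ has the form $y\mapsto ay^{\#\mathbb F}$ with $a$ in the maximal ideal. This has no nonzero fixed point, which proves the claim.

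The sheaf $\tilde{\mathcal O}(-D)$ has cohomology only in degree $N$, with basis the Čech classes $x^{-\beta}$ for which all $\beta_i\ge1$ and $\sum\beta_i<D$. The constant term pairing identifies this module with the dual of the submodule $M_D\subset M$ of polynomials of degree less than $D$. Under this identification $r\sigma$ becomes $\lambda\mapsto\sigma\circ\lambda\circ\Psi$. Lemma 2.3, applied on $X$, now gives
$$Rf_!\mathcal F_r\cong\mathrm{Sol}(M_D)[-N],$$
together with flatness and compatibility with reduction.

For $D'>D$, the inclusion $\tilde{\mathcal O}(-D')\subset\tilde{\mathcal O}(-D)$ is a map of resolutions of the same sheaf. So restriction from $\mathrm{Sol}(M_{D'})$ to $\mathrm{Sol}(M_D)$ is an isomorphism. Passing to the limit proves (a).

In situation (b), let $a$ be a large power of $p$. Then $r_a=r\sigma(h^a)/h^a$ is a polynomial divisible by $h$, and is a unit exactly on $U$. Multiplication by $h^a$ identifies $\mathcal F_{r_a}$ with $\mathcal F_r$, and
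$$\Psi(y/h^a)=\psi(r_ay)/h^a.$$
Apply (a) to each $r_a$. For $a'>a$, multiplication by $h^{a'-a}$ gives a map of resolutions, so the transition maps are again isomorphisms. Passing to the limit proves (b). $\square$

(2.6) The following notion is modelled on Anderson's nuclei [2]. Elements $e_1,\dots,e_m$ of $M$ form a *core* if their images in $M/\mathfrak mM$ are a basis of a free $\Psi$-stable submodule $\bar E$, and every element of $M/\mathfrak mM$ is carried into $\bar E$ by some power of $\Psi$.

An element of $M$ is *$\Psi$-negligible* if a power of $\Psi$ kills it. Given a core, we say that $B\in M_m(\tilde R)$ *represents* $\Psi$ if each of the elements
$$\varepsilon_i=\Psi e_i-\sum_j\sigma^{-1}(B_{ij})e_j$$
lies in $\mathfrak mM$ and is $\Psi$-negligible.

**Lemma 2.7.** (i) *If $B$ represents $\Psi$, then $Rf_!\mathcal F_r\cong\mathcal L_B[-N]$.*

(ii) *Suppose that $\Psi\bar E=\Psi^2\bar E$. If $\nu\ge1$ and $B$ represents $\Psi$ on $M/\mathfrak m^\nu M$, then some $B'\equiv B\pmod{\mathfrak m^\nu}$ represents $\Psi$ on $M$.*

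*Proof.* (i) A section $\lambda$ of $\mathrm{Sol}(M)$ kills negligible elements. Hence $\lambda\mapsto(\lambda(e_i))_i$ maps $\mathrm{Sol}(M)$ to $\mathcal L_B$. Modulo $\mathfrak m$ this map is an isomorphism, since a solution on $\bar E$ extends uniquely by the formula $\lambda(y)=\sigma^T\lambda(\Psi^Ty)$, for $T$ large. Both sheaves are flat, so the map is an isomorphism.

(ii) By induction we may assume that $\mathfrak m^{\nu+1}=0$. For large $T$ we have $\Psi^T\varepsilon_i=\sum_l a_ly_l$ with $a_l\in\mathfrak m^\nu$. After increasing $T$, each $\bar y_l$ lies in $\Psi\bar E=\Psi^T\bar E$. Thus $\Psi^T\varepsilon_i=\Psi^Te$ for some $e\in\sum_j\mathfrak m^\nu\tilde Re_j$. Modify the $i$th row of $B$ accordingly. $\square$

(2.8) Suppose now that $\Lambda$ is a quotient of $\mathfrak o$. Let $\mathrm{AH}(t)=1+t+\cdots\in\mathbb Z_p[[t]]$ be the Artin–Hasse exponential, and put
$$\theta(t)=\prod_{j=0}^{b-1}\mathrm{AH}(\pi t^{p^j}).$$
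By Dwork's splitting formula [10], Frobenius acts on the stalk of $\mathcal F_\theta$ at a closed point $t$ of $\mathbb A^1_k$ by $\mathrm{AH}(\pi)^{\operatorname{Tr}t}$. Here $\mathrm{AH}(\pi)$ is a primitive $p$th root of unity, and the trace is to $\mathbb F_p$. By the Chebotarev theorem, $\mathcal F_\theta$ is the Artin–Schreier sheaf attached to $z^p-z=t$.

Given a finite sum of Laurent monomials $g=\sum_lc_lx^{a_l}$, put
$$z_l=[c_l]x^{a_l},\qquad \Theta=\prod_l\theta(z_l).$$
By Lemma 2.3, $\mathcal F_\Theta$ is the Artin–Schreier sheaf attached to $z^p-z=g$.

Suppose that we are in situation (b), with the $x_i$ invertible on $U$. Replacing $r$ by $r\Theta$ replaces $\Psi$ by $\Psi'=\Psi\circ\Theta$. Since $\Theta\circ\Psi=\Psi\circ\sigma(\Theta)$, we have
$$\Psi'^{\,T-1}(\Psi'y-\Psi y)=\Psi^T\bigl((\Theta-1)\,\sigma(\Theta)\cdots\sigma^{T-1}(\Theta)\,y\bigr).\tag{2.9}$$
Expand the product on the right. Each term is a $\mathbb Z_p$-multiple of a product of factors $\pi z_l^{p^j}$ with $0\le j<bT$, repetitions being allowed. At least one of these factors has $j<b$.

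(2.10) We shall combine (2.9) with an elementary fact: *a sum of $\mu$ powers of $p$, the least of which is $p^a$, has $p$-adic valuation at most $a+\mu-1$.* Indeed, each carry in base $p$ lowers the sum of the digits, so there are at most $\mu-1$ carries.

## 3. Reduction to rank one

Here and in Sections 4 and 5 we take $k=\mathbb F_p$.

**Proposition 3.1.** *Let $B\in M_m(\tilde R)$, and put*
$$r=\sum_{i,j}B_{ij}\,x_j^p\,\frac{(x_1\cdots x_m)^{p-1}}{x_i}\in\tilde R[x_1,\dots,x_m].$$
*Let $f:U\to X$ be as in* (2.4)(a). *Then $Rf_!\mathcal F_r\cong\mathcal L_B[-m]$.*

*Proof.* The polynomial $r$ is homogeneous of degree $(p-1)(m+1)$. So $\Psi$ sends elements of degree $m+1+\delta$ to elements of degree $m+1+\delta/p$, and elements of degree other than $m+1$ are negligible. The part of $M$ of degree $m+1$ has basis $e_i=x_i\cdot x_1\cdots x_m$.

The exponents of $x_j^p(x_1\cdots x_m)^px_i/x_{i'}$ are all divisible by $p$ only if $i'=i$. Hence $\Psi e_i=\sum_j\sigma^{-1}(B_{ij})e_j$. Thus the $e_i$ form a core and $B$ represents $\Psi$, so Lemma 2.7 applies. $\square$

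(3.2) *Proof of Theorem 1.7.* Apply the construction in Lemma 2.3(ii) to the reductions of $\rho$ modulo all powers of $\mathfrak m$. The inverse limit of the modules $\mathcal E$ is finite projective over the inverse limit of the rings $\tilde R$. We may therefore choose the matrices $B$ compatibly.

Proposition 3.1 then gives a single $f:U\to X$ and a lisse rank one $\Lambda$-sheaf $\mathcal F$ on $U$, such that $Rf_!\mathcal F$ is $\rho$ placed in degree $m$. Regard $\mathcal F$ as a torsor under $\Lambda^\times=\mathbb F^\times\times(1+\mathfrak m)$. Push it out along the tautological character $\Lambda^\times\to\tilde\Lambda^\times$, to obtain a rank one $\tilde\Lambda$-sheaf $\tilde{\mathcal F}$.

By (1.1), applied to the finite quotients of $\tilde\Lambda$, the sheaf $R^mf_!\tilde{\mathcal F}$ is lisse and free of rank $d$, and it lifts $\rho$. At a classical point, $\tilde{\mathcal F}$ becomes a direct summand of the push-forward of $\overline{\mathbb Q}_p$ from a finite étale cover of $U$. This cover is smooth and affine over $X$. $\square$

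## 4. Complements of hypersurfaces

(4.1) A *hypersurface complement* over an affine scheme $S$ is a principal open subset of some $\mathbb A^e_S$. Pull-backs, fibre products and composites of hypersurface complements are hypersurface complements.

Give variables $y_1,\dots,y_e$ positive integer weights $w_i$, and put $w=\sum w_i$. Let $h\in\mathbb Z[t][y]$ be homogeneous of weight $w$ and nonzero modulo $p$, and consider $g:D(\bar h)\to\mathbb A^1_{\mathbb F_p}$. Apply (2.4)(b) with $r=1$ over $\mathbb F_p[t^{1/p^\infty}]$, identifying $t$ with $[t]$.

Modulo $p$, the operator $\psi$ sends a pole of order $a$ along $h$ to a pole of order at most $\lceil a/p\rceil$. Also $\psi(P/h)=\psi(h^{p-1}P)/h$. Counting weights as in Proposition 3.1 shows that
$$\omega=y_1\cdots y_e/h$$
is a core. Let $a(t)$ be the coefficient of $(y_1\cdots y_e)^{p-1}$ in $h^{p-1}$. Then $\psi\omega\equiv\sigma^{-1}(a)\omega\pmod p$, and so
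$$Rg_!\mathbb F_p\cong\mathcal L_{a}[-e].$$

For example, take
$$h=y_1^{p-1}+\cdots+y_{p-2}^{p-1}-t\,y_{p-1}^{p-1}.$$
Then $a=-(p-1)!\,t\equiv t$. We obtain a hypersurface complement over $\mathbb G_m$ with $Rg_!\mathbb Z_p=\mathcal K_0[1-p]$, where $\mathcal K_0$ is lisse of rank one and $\mathcal K_0/p\cong\mathcal F_t$.

**Lemma 4.2.** *For each $j\ge1$ there is a hypersurface complement $g$ over $\mathbb A^1_{\mathbb F_p}$, of some relative dimension $e$, such that $Rg_!\mathbb Z_p=\mathcal K_j[-e]$ with $\mathcal K_j$ lisse of rank one, and $\mathcal K_j/p^{j+1}$ is obtained from the torsor $z^p-z=t$ by an isomorphism $\mathbb F_p\cong(1+p^j\mathbb Z_p)/(1+p^{j+1}\mathbb Z_p)$.*

*Proof.* Taking a $p$-fold fibre product raises $\mathcal K_j$ to the $p$th power. This produces $\mathcal K_{j+1}$ unless $p=2$ and $j=1$. So we need only treat $j=1$, and $j=2$ when $p=2$. In the first case take $p$ variables of weight $1$. In the second take three variables of weights $1,1,2$. In both cases put
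$$h=y_1\cdots y_e-t\sum_iy_i^{w/w_i}.$$

A product of the monomials $y_i^{w/w_i}$ is a power of $y_1\cdots y_e$ only if the number of factors is a multiple of $w$. Since $w\ge p$, we have $a(t)=1$. Thus $\mathcal K_j=R^eg_!\mathbb Z_p$ is lisse of rank one, and the other cohomology sheaves vanish.

Take $\Lambda=\mathbb Z/p^{j+1}$. By Lemma 2.7, some $u\in\tilde R=\Lambda[t^{1/p^\infty}]$ represents $\psi$, and $\mathcal K_j/p^{j+1}\cong\mathcal F_u$. We compute $u$ by Dwork's method [11], in the form given to it in [3].

Expand the elements of $M$ in ascending powers of $t$, and let $\lambda_0$ be the constant term in $y$. This functional takes values in $\bigcup_a\Lambda[[t^{1/p^a}]]$, and satisfies $\lambda_0=\sigma\circ\lambda_0\circ\psi$. It therefore kills negligible elements, and $F=\lambda_0(\omega)$ satisfies $F(t)=u\,F(t^p)$. Explicitly,
$$F(t)=\sum_{i\ge0}\frac{(wi)!}{\prod_l(w_li)!}\,t^{wi}.$$

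Let $s(i)$ be the sum of the digits of $i$ in base $p$. All the $w_l$, and $w$ itself, are powers of $p$. So the $i$th coefficient has valuation $(e-1)s(i)/(p-1)=j\,s(i)$. If $i$ is a power of $p$, this coefficient is $(-p)^j$ modulo $p^{j+1}$, because $a!/(-p)^{v_p(a!)}\equiv1\pmod p$ when $a$ is a power of $p$. Hence, modulo $p^{j+1}$,
$$F=1+(-p)^j\sum_{i\ge0}t^{wp^i},\qquad u=1+(-p)^jt^w.$$
The section $1+p^jz$ lies in $\mathcal F_u$ exactly when $z-z^p=(-1)^jt^w$. Since $w$ is a power of $p$, this torsor is isomorphic to $z^p-z=\pm t$. $\square$

**Proposition 4.3.** *For every $\mathbb Z/p^n$-local system $\mathcal L$ on $X$ there are an integer $N_0$ and a polynomial $h\in R[x_1,\dots,x_{N_0}]$, with $h(0)=1$, such that the projection $g:D(h)\to X$ satisfies $Rg_!\mathbb Z/p^n\cong\mathcal L[-N_0]$.*

*Proof.* Write $\mathcal L=\mathcal L_B$, and let $U$ and $\mathcal F_r$ be as in Proposition 3.1. The pull-back of $\mathcal K_0$ by $\bar r:U\to\mathbb G_m$ is isomorphic to $\mathcal F_r$ modulo $p$.

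Suppose that a rank one sheaf $\mathcal G$ on $U$ is isomorphic to $\mathcal F_r$ modulo $p^j$, where $1\le j<n$. Modulo $p^{j+1}$, the sheaf $\mathcal F_r\otimes\mathcal G^{-1}$ then comes from a torsor under $(1+p^j\mathbb Z_p)/(1+p^{j+1}\mathbb Z_p)$. As $U$ is affine, this torsor has the form $z^p-z=t$ for some $t\in\mathcal O(U)$. So $\mathcal G\otimes t^*\mathcal K_j$ is isomorphic to $\mathcal F_r$ modulo $p^{j+1}$.

By induction, $\mathcal F_r$ is the reduction modulo $p^n$ of a tensor product of pull-backs of $\mathcal K_0,\dots,\mathcal K_{n-1}$. Form the fibre product over $U$ of the corresponding hypersurface complements. By the Künneth formula and Proposition 3.1, this is a hypersurface complement $D(h_1)\subset\mathbb A^{N_1}_X$ whose cohomology with compact supports is $\mathcal L[-N_1]$.

Finally put $N_0=N_1+1$ and $h=1-x_{N_0}h_1$. The zero locus of $h$ is isomorphic to $D(h_1)$. Affine space has no cohomology with compact supports and coefficients $\mathbb Z/p^n$, as one sees from Proposition 2.5 with $r=1$. The localization triangle gives the result. $\square$

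## 5. Proof of Theorem 1.2

(5.1) Let $h$ be as in Proposition 4.3. Put $s=n(p-1)$ and $N=N_0+s$. Give $\mathbb P=\mathbb P^N_X$ homogeneous coordinates $x_0,\dots,x_{N_0},u_1,\dots,u_s$, and let $h^*$ be a homogenization of $h$ with respect to $x_0$. Choose $c\ge1$ so that the form
$$H=\bigl(x_0^c\,u_1\cdots u_s\,(h^*)^{p-1}\bigr)^p$$
has degree $(p-1)w$ for an integer $w$. Put $D=pw$; then $D\geq4$. Introduce new linear coordinates
$$(y_1,\dots,y_{N+1})=(x_1,\dots,x_{N_0},\,u_1-x_0,\dots,u_s-x_0,\,x_0),$$
and the form
$$Q=\sum_{i=1}^Ny_i^{D-1}y_{i+1}.$$
Define $Y$, in the total space of $\mathcal O_{\mathbb P}(w)$, by the equation
$$z^p-Hz=Q.$$
The projection $\varphi:Y\to\mathbb P$ is finite and flat of degree $p$. In particular $f:Y\to X$ is projective.

**Lemma 5.2.** *The morphism $f$ is smooth.*

*Proof.* We apply the Jacobian criterion on the cone over $\mathbb P$. Where $H\ne0$, the derivative with respect to $z$ is nonzero. Since $H$ is a $p$th power, the other partial derivatives of the equation are those of $Q$, up to sign. It therefore suffices to show that $H$ does not vanish at a critical point of $Q$.

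Since $p\mid D$, we have
$$\partial Q/\partial y_{N+1}=y_N^{D-1},\qquad \partial Q/\partial y_i=y_{i-1}^{D-1}-y_i^{D-2}y_{i+1}\quad(2\le i\le N).$$
At a critical point these give successively $y_N=0$, $y_{N-1}=0,\dots,y_1=0$. So the only critical point in any fibre has $x_0=u_1=\dots=u_s=1$ and $x_1=\dots=x_{N_0}=0$. There $H=h(0)^{p(p-1)}=1$. $\square$

(5.3) The map $\varphi$ is étale over
$$U=D(H)=D(h)\times\mathbb G_m^s.$$
Over the complement of $U$, each geometric fibre of $\varphi$ is a single point. If $j:U\to\mathbb P$ is the inclusion, we therefore have an exact sequence
$$0\to\mathbb Z/p^n\to\varphi_*\mathbb Z/p^n\to j_!\mathcal S\to0,\tag{5.4}$$
where $\mathcal S$ is a local system of rank $p-1$ on $U$. Let $\mathrm{pr}:U\to D(h)$ be the projection.

**Proposition 5.5.** *We have $R\,\mathrm{pr}_!\,\mathcal S\cong\mathbb Z/p^n[-s]$.*

*Proof.* We first compute the rank. At a geometric point of $U$, the roots of $z^p-Hz=Q$ form an affine line over $\mathbb F_p$. Filter the functions on this line by degree. This gives a filtration of $\mathcal S/p$ with graded pieces $\kappa,\kappa^2,\dots,\kappa^{p-1}$, where $\kappa$ is a Kummer sheaf of order $p-1$ attached to $H^{1/(p-1)}$, or equivalently to $(u_1\cdots u_s)^{1/(p-1)}$.

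The cohomology with compact supports of $\mathbb G_m$ with coefficients $\mathbb F_p$ is one-dimensional, in degree one. The same is true of its Kummer cover, so the nontrivial Kummer sheaves have no cohomology. Thus only $\kappa^{p-1}=\mathbb F_p$ contributes. By (1.1), $R\,\mathrm{pr}_!\,\mathcal S$ is a $\mathbb Z/p^n$-local system of rank one in degree $s$. We must show that it is constant.

Let $V=D(h)\times\mathbb G_m^s\to U$ be the cover $u_i=v_i^{p-1}$. Its degree is prime to $p$, so our sheaf is a direct summand of the cohomology of $\mathcal S|_V$ over $D(h)$. It suffices to show that the latter is constant.

Set $x_0=1$. On $V$, rescaling $z$ by $(v_1\cdots v_sh)^p$ turns the equation of $Y$ into
$$z^p-z=g,\qquad g=Q/(v_1\cdots v_sh)^{p^2}.$$
The quotient of $\mathbb Z_p[\mathbb F_p]$ by the norm element is $\mathfrak o=\mathbb Z_p[\zeta_p]$, and $\mathfrak o/p^n=\mathfrak o/\pi^s$. Hence $\mathcal S|_V$ is the Artin–Schreier sheaf of $g$ with coefficients $\Lambda=\mathfrak o/\pi^s$.

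Write $g=\sum_lc_lv^{a_l}$ with $c_l\in\mathcal O(D(h))$. In each monomial of $Q$, at most one $u_i$ has exponent greater than $1$. Consequently:

$(*)$ for each $l$, all but at most one of the coordinates of $a_l\in\mathbb Z^s$ lie in $[-p^2,-1]$.

We apply Section 2 over the perfection of $D(h)$, with $M$ the module of Laurent polynomials in $v_1,\dots,v_s$. In the notation of (2.8), $\mathcal S|_V\cong\mathcal F_\Theta$, with $\Psi=\psi$ and $\Psi'=\psi\circ\Theta$. Since $\Theta\equiv1\pmod\pi$, the element $1$ is a core for $\Psi'$. By (2.9),
$$\Psi'^{\,T-1}(\Psi'(1)-1)=\psi^T\bigl((\Theta-1)\sigma(\Theta)\cdots\sigma^{T-1}(\Theta)\bigr).$$

As $\pi^s=0$, a nonzero term of the product on the right has fewer than $s$ factors $\pi z_l^{p^j}$. At least one of them has $j=0$. By $(*)$ there is an index $i$ for which the $i$th coordinate of $a_l$ lies in $[-p^2,-1]$ for every one of these factors. The exponent of $v_i$ in the term is then minus a sum of fewer than $sp^2$ powers of $p$, one of which is $1$. By (2.10) it is not divisible by $p^{sp^2}$.

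Thus $\psi^T$ kills every term when $T=sp^2$. So the $1\times1$ matrix $1$ represents $\Psi'$. By Lemma 2.7, the cohomology of $\mathcal S|_V$ over $D(h)$ is the constant sheaf $\Lambda$, placed in degree $s$. $\square$

(5.6) By Propositions 5.5 and 4.3, the derived push-forward of $j_!\mathcal S$ to $X$ is $\mathcal L[-N]$. The derived push-forward of $\mathbb Z/p^n$ from $\mathbb P$ to $X$ is $\mathbb Z/p^n$ in degree zero. The sequence (5.4) now gives the stated values of $R^if_*\mathbb Z/p^n$.

The same sequence exists with coefficients $\mathbb Z/p^a$ for every $a$, so the last assertion of Theorem 1.2 follows from (1.1). This completes the proof. $\square$

## 6. Proof of Theorem 1.4

(6.1) We return to a general $k$, and take coefficients in $\mathfrak o$ and its quotients. Put $m=d+\dim X$, so that $q>6p^2m^2$.

Write $\mathcal L=\mathcal L_B$ as in Lemma 2.3(ii). We may take $B$ of size $m$. Indeed, $\mathcal E/\pi$ comes from a projective module of rank $d$ over the original noetherian ring. This is generated by $m$ elements by Forster's theorem [14], and generators lift. Lift $B$ arbitrarily to $\mathfrak o\otimes_{W(k)}W(R)$.

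Put $s_i=p(m+i)$ for $1\le i\le m$, and consider the polynomial in one variable
$$h=x+\sum_{i,j}[\bar B_{ij}]\,x^{qs_j-s_i}+x^{qs_m}.$$
Every exponent except the first is divisible by $p$. Thus $\bar h$ is monic and has derivative $1$. The choice of $h$ exploits the familiar fact that one eigenspace of the cohomology of $y^{q-1}=\bar h$ has a Hasse–Witt matrix which is linear in $\bar h$ (compare [5]).

Let $r$ be any element of the $\pi$-adic completion of $\tilde R[x,1/h]$ with $r\equiv h\pmod\pi$. Modulo each power of $\pi$ we are in situation (2.4)(b), with $U=D(\bar h)\subset\mathbb G_{m,X}$. For a digit $0\le a<q$ put $\Psi_a(y)=\Psi(x^ay)$. Then
$$\Psi(x^{a+qa'}y)=x^{a'}\Psi_a(y)\qquad(a'\in\mathbb Z).$$
Put $a_0=s_m+1$.

**Lemma 6.2.** *The following statements hold modulo $\pi$.*

(i) *The elements $e_i=x^{s_i}$ form a core, $B$ represents $\Psi$, and $\Psi\bar E=\Psi^2\bar E$.*

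(ii) *Every element of $M$ is killed by a power of $\Psi_{a_0}$.*

(iii) *Let $c\in R$, and put $\xi=[c]x^{qs_j-s_i-1}$ and $\Xi=\sum_{l=0}^{b-1}\xi^{p^l}$. Then $\Psi(\Xi e_i)=\sigma^{-1}([c])e_j$, and $\Psi(\Xi e_{i'})=0$ for $i'\ne i$.*

*Proof.* Each $\Psi_a$ sends a pole of order $t\geq1$ along $\bar h$ to a pole of order at most $\lceil(t-1)/q\rceil<t$. So a power of $\Psi_a$ carries any element into $R[x,x^{-1}]$.

On monomials, $\Psi_a$ sends $x^\beta$ to a combination of the $x^{(\beta+a+e)/q}$. Here $e\in[1,qs_m]$ runs over those exponents of $h$ for which the quotient is an integer. For $a=0$ or $a=a_0$, iteration therefore brings every exponent into $[1,s_m]$. The exponents of $h$ are congruent modulo $q$ to $1$, to some $-s_i$, or to $0$.

Let $1\le\beta\le s_m$. The sum $\beta+e$ is divisible by $q$ only when $\beta=s_i$ and $e=qs_j-s_i$. This proves the first two assertions of (i). The third holds because $\Psi$ on $\bar E$ is adjoint to $\bar B\sigma$, which is the sum of a bijective operator and zero.

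On the other hand, $\beta+a_0+e$ is congruent modulo $q$ to an integer in $[2,2s_m+2]$. It is never divisible by $q$, which proves (ii).

For (iii) we must decide when $q$ divides
$$s_{i'}+e+p^l(qs_j-s_i-1).$$
If $l=0$, divisibility by $p$ forces $e=1$, and then $i'=i$. This gives the stated term.

If $0<l<b$, divisibility by $p$ forces $e\ne1$. We would then have $p^l(s_i+1)\equiv t\pmod q$ for an integer $t$ with $|t|\le2pm$. Since $p\nmid s_i+1$, this gives $v_p(t)=l$, and so $p^l\le2pm$. But then
$$0<p^l(s_i+1)-t\le4p^2m^2+4pm<q,$$
a contradiction. $\square$

(6.3) The next proposition changes one entry of a representing matrix by an arbitrary multiple of $\pi^\nu$, using only a twist of order $p$.

Fix $\nu\ge1$, and fix $i,j,c$ as in Lemma 6.2(iii). Given $L$ and integers $a_1,\dots,a_{\nu-1}\in[1,q^L]$, define $a_\nu$ by
$$a_1+\dots+a_\nu=qs_j-s_i-1.$$
Let $z_l$, $\Theta$ and $\Psi'$ be attached by (2.8) to
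$$x^{a_1}+\dots+x^{a_{\nu-1}}+cx^{a_\nu}.$$
Thus $z_1\cdots z_\nu=\xi$. Write $E_{ij}$ for the matrix unit.

**Proposition 6.4.** *Suppose that $B'$ represents $\Psi$ modulo $\pi^{\nu+1}$. Then $B'+\pi^\nu[c]E_{ij}$ represents $\Psi'$ modulo $\pi^{\nu+1}$, for a proportion of the tuples $(a_1,\dots,a_{\nu-1})$ which tends to $1$ as $L\to\infty$.*

*Proof.* We work modulo $\pi^{\nu+1}$.

*Step 1: exponents which are killed.* There is a finitely generated submodule $M_0\subset M$ which contains the core and is stable under all the $\Psi_a$. To see this, let $t$ be a large power of $p$, so that $r_t=r\sigma(h^t)/h^t$ is a polynomial. Then $\Psi_a(y/h^t)=\psi(x^ar_ty)/h^t$. We may take for $M_0$ the span of the $x^\beta/h^t$ with $|\beta|$ less than a large constant.

By Lemma 6.2(ii) there is an integer $I$ with $\Psi_{a_0}^IM_0=0$. Neither $M_0$ nor $I$ depends on $L$ or on the chosen tuple.

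Call an integer $A$ *blocked* if the first $L$ digits $d_0,\dots,d_{L-1}$ of its $q$-adic expansion include $I$ consecutive digits equal to $a_0$. For $y\in M_0$ we have
$$\Psi^L(x^Ay)=x^{A'}\Psi_{d_{L-1}}\cdots\Psi_{d_0}(y)$$
for an integer $A'$. This vanishes when $A$ is blocked.

*Step 2: the terms of* (2.9). Take $T=L$ in (2.9). A nonzero term of the product is a multiple of $\pi^\mu z_1^{\lambda_1}\cdots z_\nu^{\lambda_\nu}$, with $1\le\mu\le\nu$. Each $\lambda_l$ is a possibly empty sum of powers of $p$ less than $q^L$. There are $\mu$ such powers in all, and at least one of them is less than $q$. In particular there are at most $(bL+1)^{\nu^2}$ possible tuples $(\lambda_l)$. By (2.10), some $\lambda_l$ is not divisible by $q^{\nu+1}$.

Suppose that all the $\lambda_l$ are congruent modulo $q^{\nu+1}$. Then none of them is zero. So $\mu=\nu$, each $\lambda_l$ is a single power of $p$, and these powers are equal and less than $q$. The terms of this kind add up to $\pi^\nu\Xi$.

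For any other term there is an index $l<\nu$ such that $q^{\nu+1}\nmid\lambda_l-\lambda_\nu$. The exponent of $x$ in that term is
$$A=\lambda_\nu(qs_j-s_i-1)+\sum_{l<\nu}(\lambda_l-\lambda_\nu)a_l.$$
Let the corresponding $a_l$ vary, keeping the others fixed. Then $A$ modulo $q^L$ is uniformly distributed on a coset of a subgroup containing $q^{\nu+1}\mathbb Z/q^L\mathbb Z$. So its digits in positions $\nu+1,\dots,L-1$ are independent and uniformly distributed.

The proportion of tuples $(a_l)$ for which at least one of these exponents $A$ is not blocked is therefore at most
$$(bL+1)^{\nu^2}\,(1-q^{-I})^{\lfloor(L-\nu-1)/I\rfloor}.$$
This tends to $0$ as $L\to\infty$.

*Step 3: conclusion.* Choose a tuple for which all these exponents are blocked. For $y\in M_0$, formula (2.9) becomes
$$\Psi'^{\,L-1}(\Psi'y-\Psi y)=\pi^\nu\Psi^L(\Xi y).$$
Since $\Psi'\equiv\Psi\pmod\pi$, it follows that
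$$\Psi'y-\Psi y-\pi^\nu\Psi(\Xi y)\ \text{ is }\Psi'\text{-negligible for every }y\in M_0.\tag{6.5}$$

If $y\in M_0\cap\pi M$, the last term in (6.5) is zero, and $\Psi y$ again lies in $M_0\cap\pi M$. By induction on the power of $\Psi$ which kills $y$, every $\Psi$-negligible element of $M_0\cap\pi M$ is thus $\Psi'$-negligible. This applies to the elements $\varepsilon_{i'}$ attached to $B'$ in (2.6). Now take $y=e_{i'}$ in (6.5), and use Lemma 6.2(iii). $\square$

(6.6) We construct the sheaf. Begin with
$$r_0=h\cdot\bigl(\sigma(h)/h^q\bigr)^{1/(q-1)},$$
where the root is the one congruent to $1$ modulo $\pi$. Since $r_0^{q-1}=\sigma(h)/h$, the sheaf $\mathcal F_{r_0}$ has order dividing $q-1$. It is therefore the Teichmüller lift of $\mathcal F_{\bar h}$. This is the Kummer sheaf attached to a faithful character of the group $k^\times$ of the cover $y^{q-1}=\bar h$.

By Lemma 6.2(i), $B$ represents the operator $\Psi$ of $r_0$ modulo $\pi$. Suppose that $B$ represents the operator of some $r$ modulo $\pi^\nu$. By Lemma 2.7(ii), a matrix $B'\equiv B\pmod{\pi^\nu}$ represents it modulo $\pi^{\nu+1}$. Apply Proposition 6.4 once for each entry of $B-B'$. This multiplies $r$ by finitely many factors $\Theta$, after which $B$ represents the operator modulo $\pi^{\nu+1}$. Continue until $B$ represents $\Psi$ modulo $\pi^\nu$, where $\nu=\max(n,3)$.

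We make one more twist, to control the poles. Apply Lemma 2.7(ii) and Proposition 6.4 with this $\nu$ and with $c=1$. Afterwards $B$ still represents the operator modulo $\pi^n$. Since $\nu\ge3$, a positive proportion of the tuples satisfy
$$a_1>q^L/2>a_2,\dots,a_{\nu-1},\qquad p\nmid a_1a_\nu.$$
We may therefore impose these conditions, with $L$ as large as we please.

The resulting sheaf $\mathcal F=\mathcal F_r$ on $U$ is the tensor product of the Kummer sheaf and the Artin–Schreier sheaf of some $g\in R[x,x^{-1}]$. The function $g$ has poles at $0$ and $\infty$, of orders prime to $p$, with leading coefficients $1$. By Lemma 2.7(i) and (1.1), the cohomology with compact supports of $\mathcal F$ over $X$ is a lisse free $\mathfrak o$-sheaf $\mathcal T$ of rank $d$, placed in degree one, and $\mathcal T/\pi^n\cong\mathcal L$.

(6.7) We construct the curve. The sheaf $\mathcal F$ is attached to the $G$-torsor
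$$C^\circ\to U:\qquad y^{q-1}=\bar h(x),\qquad z^p-z=g(x),$$
by a faithful character $\chi$ of $G$.

To compactify $C^\circ$, treat the $\bar B_{ij}$ and the non-extreme coefficients of $g$ as coordinates on an affine space $S$ over $k$. Normalize $\mathbb P^1_S$ in the resulting cover. The branch divisor $\{\bar h=0\}\cup\{\infty\}$ is étale over $S$. Étale locally near a point of it, there is a relative coordinate $t$ such that $\bar h$ is a power of $t$ times the $(q-1)$st power of a unit, and $g$ is either regular or a negative power of $t$. Here we use that the orders of the poles of $g$ are prime to $p$.

The cover is thus étale locally the product of $S$ with a cover of the $t$-line, so its normalization is smooth over $S$. Pulling back to $X$ gives a smooth projective curve $f:C\to X$ containing $C^\circ$. Its geometric fibres are connected, because the cover is totally ramified over $x=0$.

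The cohomology with compact supports of $C^\circ$ over $X$, with coefficients $\mathbb Z_p$, is a sheaf $\mathcal H$ placed in degree one. The projection formula gives
$$\mathcal H\otimes_{\mathbb Z_p[G],\chi}\mathfrak o\cong\mathcal T.$$

The map $\mathcal H\to R^1f_*\mathbb Z_p$ is surjective. On each geometric fibre, its kernel is a quotient of the permutation module on the points of $C\setminus C^\circ$. Each of these points is fixed by a nontrivial element of $k^\times$, because $\bar h$ has simple zeroes and its degree $qs_m$ is not divisible by $q-1$. As $\chi$ is faithful, the kernel has no component on which $k^\times$ acts through $\chi$. Hence
$$R^1f_*\mathbb Z_p\otimes_{\mathbb Z_p[G],\chi}\mathfrak o\cong\mathcal T.$$
This proves Theorem 1.4. $\square$

(6.8) *Proof of Corollary 1.5.* Apply the theorem to the dual of $\mathcal L$, and let $J$ be the Jacobian of $C$. The Tate module $T_pJ=\varprojlim J[p^a](\overline K)$ is the $\mathbb Z_p$-dual of $H^1(C_{\overline K},\mathbb Z_p)$.

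By (6.7), the module $H^1(C_{\overline K},\mathbb Z_p)\otimes_{\mathbb Z_p[k^\times],\chi}W(k)$ is the cohomology of a rank one $W(k)[\mathbb F_p]$-sheaf on $U_{\overline K}$. By (1.1) it is free over the group ring $W(k)[\mathbb F_p]$. This ring is self-dual as a module over itself. It follows that $T_pJ\otimes_{\mathbb Z_p[G]}\mathfrak o$ is the $\mathfrak o$-dual of $\mathcal T$, and in particular is torsion free.

The image of $\chi:\mathbb Z[G]\to\mathfrak o$ is $\mathbb Z[\zeta_{p(q-1)}]$. Let $\mathfrak a$ be the kernel, and put $A=J/\mathfrak aJ$. Then $T_pA$ is the torsion free quotient of $T_pJ/\mathfrak aT_pJ$. Hence $T_{\mathfrak p}A\cong\mathcal T^\vee$, and reduction modulo $\mathfrak p^n$ gives the corollary. $\square$

## 7. Automorphy of representations modulo $p^n$

(7.1) Fix a prime $\ell\ne p$ and an embedding of $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_\ell$. We use four known results.

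(a) Let $Z$ be a separated scheme of finite type and of dimension $e$ over a finite field $\kappa$. The eigenvalues of Frobenius on $H^i_c(Z_{\bar\kappa},\overline{\mathbb Q}_\ell)$ are algebraic integers, and are divisible by $\#\kappa$ if $i>e$ (Deligne, [9, XXI, 5.5.3]).

(b) Let $\mathcal F$ be a lisse sheaf of free $W(\mathbb F)$-modules on $Z$, where $\mathbb F$ is a finite field of characteristic $p$. The ratio of $L(Z,\mathcal F)$ to the $L$-function of $R\Gamma_c(Z_{\bar\kappa},\mathcal F)$ has neither zeroes nor poles on the closed unit disc. This is Katz's conjecture, proved in [12, 1.8].

(c) Consider an irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf with algebraic Frobenius eigenvalues on a smooth curve over a finite field. Its Frobenius polynomials are the Hecke polynomials of a cuspidal automorphic representation (Lafforgue [18]). They are also the Frobenius polynomials of an overconvergent $F$-isocrystal with coefficients $\overline{\mathbb Q}_p$ (Abe [1]). These results are stated for determinants of finite order, and one reduces to that case by a constant twist.

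(d) On a dense open subset of a smooth curve, a convergent $F$-isocrystal has a slope filtration. The graded piece of slope zero corresponds to a $p$-adic representation of the fundamental group with the same Frobenius polynomials (Grothendieck, Katz and Crew; see [16, 3.7, 3.12, 4.2, 9.4]).

(7.2) *Proof of Theorem 1.9.* Let $X$ be a smooth affine curve with function field $K$ on which $\rho$ is unramified. There are a smooth affine morphism $g:U\to X$, of some relative dimension $e$, and a rank one sheaf $\mathcal F$ of finite order on $U$, such that
$$Rg_!\mathcal F=\mathcal T[-e]$$
with $\mathcal T$ a lisse free lift of $\rho$. If $\Lambda=\mathbb Z/p^n$, use Proposition 4.3 with $\mathcal F=\mathbb Z_p$. If $\Lambda$ is a finite field, use (3.2), where now $\tilde\Lambda=W(\Lambda)$. The sheaf $\mathcal T\otimes\overline{\mathbb Q}_p$ is irreducible, since $\rho$ is absolutely irreducible modulo $p$.

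Let $\mathcal F_\ell$ be the $\overline{\mathbb Q}_\ell$-sheaf given by the same character as $\mathcal F$. Shrink $X$ so that $\mathcal M=R^eg_!\mathcal F_\ell$ is lisse, and let $v$ be a closed point of $X$.

Since $U_v$ is smooth and affine, $H^i_c(U_{\bar v},\mathcal F_\ell)$ vanishes for $i<e$. Apply (a) to a finite étale cover trivializing $\mathcal F$. We find that the eigenvalues of $\phi_v$ on $\mathcal M$ are algebraic integers, and that no eigenvalue in degree $i>e$ is a $p$-adic unit. Comparing Grothendieck's trace formula for $U_v$ with (b), we conclude that the unit factor of $\det(1-t\phi_v,\mathcal M)$ is $\det(1-t\phi_v,\mathcal T)$.

Let $\mathcal M_1,\dots,\mathcal M_a$ be the irreducible constituents of $\mathcal M$. By (c) and (d), after shrinking $X$ again, there are lisse $\overline{\mathbb Q}_p$-sheaves $\mathcal T_j$ whose Frobenius polynomials are the unit factors of those of the $\mathcal M_j$. By the Chebotarev theorem, the semisimplification of $\bigoplus_j\mathcal T_j$ is $\mathcal T\otimes\overline{\mathbb Q}_p$.

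As this sheaf is irreducible, exactly one $\mathcal T_j$ is nonzero, and it is isomorphic to $\mathcal T\otimes\overline{\mathbb Q}_p$. The cuspidal representation $\Pi$ attached by (c) to the corresponding $\mathcal M_j$ has the required properties. $\square$

The factors of a Hecke polynomial outside its unit factor reduce to $1$ over $\overline{\mathbb F}_p$. So the third theorem of the introduction is the case of Theorem 1.9 in which $\Lambda$ is a field.
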